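# Non-existence of strong regular reflections in self-similar Euler flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the reflection of a plane shock by a ramp, and supersonic flow onto a wedge, for the full Euler equations of an ideal gas. The shock relations allow a weak and a strong shock at the reflection point. For potential flow the strong shock is known not to extend to a global self-similar solution. We prove this for Euler flow, with vorticity, entropy gradients and slip lines, for all shock strengths and wall angles, provided the stagnation points are nondegenerate in a topological sense. The same argument shows that transonic reflected shocks are convex. In several cases we also remove the nondegeneracy assumption.

## 1 Introduction

A shock wave that runs into a solid wall is reflected. In *regular reflection* (RR) the incident and reflected shocks meet in one point of the wall, the *reflection point*. The reflected shock has to turn the flow parallel to the wall. In general two shocks do so, a *weak-type* and a *strong-type* one, and both satisfy the entropy condition. The same choice arises at the tip of a wedge in a supersonic stream. The weak-type shock is the one commonly observed. Explaining this from the equations is a problem that goes back to Prandtl and von Neumann [6, 11].

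Two self-similar problems serve as the standard test. In *classical regular reflection* a plane shock travels along a wall and climbs a ramp. In *supersonic wedge flow* a uniform stream meets a wedge at time $0$.

For potential flow both are well understood. Weak-type solutions were constructed by Chen and Feldman [2, 3], Elling and Liu [9], and Bae, Chen and Feldman [1]. Their transonic shocks are convex [4]. Elling [8] proved that the strong-type analogues do not exist (see also [1, Appendix B]).

Potential flow neglects the entropy and vorticity produced by a curved shock. That is hard to justify for the strong-type shock, which is usually strong even when the incident shock is weak. So the question really concerns the full Euler equations. For them there are linear stability results [16] and results on steady flow [13], but we know of no counterpart of [8] or [4].

The proof in [8] is a maximum principle for the velocity potential, which Euler flow does not have. The pressure still solves an elliptic equation, and Serre [14] found a minimum principle for it. However, the equation degenerates at *stagnation points*, the zeros of $v-x/t$, and these always occur. At a saddle of the streamlines the pressure can have a true maximum. At a node, streamlines of different entropy merge and the vorticity is singular [5, 14].

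In this article we prove the following, for a $C^1$ reflected shock with a pseudo-subsonic region of continuous pressure behind it.

1. If the stagnation points are *simple* (Definition 3), the reflection is not strong-type and the reflected shock is convex. This holds for both problems and all parameters. No smallness or monotonicity is assumed, and there may be any finite number of stagnation points.
2. If there is only one node, it may be arbitrarily degenerate. Strong-type reflection is then impossible for every wedge, and for every ramp above an explicit angle ($50.8^\circ$ in air).
3. For steep ramps the flow behind the shock may be any bounded entropy solution.

We keep the plan of [8]: a global argument forces an extremum into the reflection point, and a local argument shows that a strong-type shock does not allow one there. Both arguments are different from those in [8]. Instead of excluding pressure maxima we count them. Each simple node requires one more maximum, and nodes outnumber saddles, so one maximum is left over for the reflection point. The relation between streamline type and pressure type at a smooth stagnation point is familiar from conical flow [15]. Following the flow angle along level curves is a method of steady gas dynamics [12, 13].

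## 2 Self-similar Euler flow

### 2.1 Equations

We consider an ideal gas with $\gamma>1$. Sound speed, entropy and enthalpy are
$$c^2=\gamma p/\rho,\qquad s=\log(p^{1/\gamma}/\rho),\qquad h=h(p,s)=\tfrac{\gamma}{\gamma-1}p^{1-1/\gamma}e^s,$$
so that $dh=h\,ds+dp/\rho$. A self-similar flow depends only on $\xi=x/t\in\mathbb R^2$. Let $z=v-\xi$ be the *pseudo-velocity*, $q=|z|$ and $L=q/c$. Where the flow is $C^1$, the Euler equations are
$$\nabla\cdot(\rho z)=-2\rho,\qquad \rho\,z\cdot\nabla v=-\nabla p,\qquad z\cdot\nabla s=0.\tag{1}$$
*Streamlines* are the solutions of $d\xi/d\tau=z$. For a constant $\lambda>0$ put
$$b_\lambda=\tfrac12q^2+h(p,s)-h(\lambda,s).$$
Then (1) gives
$$\nabla\cdot(p^{1/\gamma}z)=-2p^{1/\gamma},\qquad z\cdot\nabla b_\lambda=-q^2.\tag{2}$$

Suppose a streamline ends in a stagnation point $y$, and $p\le p(y)$ along it. Then $b=b_{p(y)}$ tends to $0$ at $y$ and decreases at rate $q\ge\sqrt{2b}$ per unit length. Hence on this streamline
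$$|\xi-y|\le\sqrt{2b(\xi)}.\tag{3}$$

### 2.2 Symmetries and slip condition

A change of observer shifts $v$ and $\xi$ by the same vector. We always use the observer for whom the constant state $I$ ahead of the reflected shock is at rest. At a wall $z$ is tangential, so the flow can be continued across a straight wall by mirror reflection.

### 2.3 Pressure

Let $\alpha$ be the polar angle of $z$, and $M=\mathrm{Id}-zz^T/c^2$. This matrix is positive definite for $L<1$. At a point where $z=(q,0)$, (1) and (2) give
$$\rho q\,\partial_1v_2=-\partial_2p,\qquad \rho q\,\partial_2v_2=(1-L^2)\,\partial_1p.$$
Consider a curve with unit normal $n$, traversed in the direction $n^\perp$ ($n$ rotated counterclockwise). Let $'$ denote the derivative with respect to arc length. Then
$$\alpha'+\frac{z\cdot n}{q^2}=\frac{z\times v'}{q^2}=\frac{n\cdot M\nabla p}{\rho q^2}.\tag{4}$$
Thus $M\nabla p/(\rho q^2)-z/q^2$ is a rotated gradient of $\alpha$. Taking the divergence and using (2),
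$$\nabla\cdot\frac{M\nabla p}{\rho q^2}=\nabla\cdot\frac z{q^2}=\frac{2-L^2}{\rho q^4}\,z\cdot\nabla p\tag{5}$$
in the weak sense. No derivative of $\rho$ or $q$ appears in the coefficients. Equation (5) also holds across a streamline at which $p$ and $\alpha$ are Lipschitz and $\rho,q$ are bounded above and below, because $z/q^2$ has no flux through it.

We will also use the field
$$Y_\lambda=\Big(\frac p\lambda\Big)^{1/\gamma}\frac z{2b_\lambda},\qquad \nabla\cdot Y_\lambda=-\Big(\frac p\lambda\Big)^{1/\gamma}\,\frac{h(p,s)-h(\lambda,s)}{b_\lambda^2}.\tag{6}$$
It equals $z/q^2$ where $p=\lambda$. So if $L<1$ and $n$ is the outer normal of $\{p>\lambda\}$, then (4) gives
$$\alpha'+Y_\lambda\cdot n\le0\qquad\text{on the isobar }\{p=\lambda\}.\tag{7}$$

Where the flow is $C^1$ and $0<L<1$, (5) implies $p\in W^{2,4}_{loc}$. The critical values of such a function in the plane form a null set [7]. The same is true for the restriction of $p$ to a $C^1$ boundary arc. In (7) we always take $\lambda$ outside these null sets.

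### 2.4 Shock conditions

Let $n$ be the unit normal of a shock, pointing into state $I$. Put
$$\sigma=\xi\cdot n,\qquad \zeta=\xi\cdot n^\perp,\qquad r=|\xi|=\sqrt{\sigma^2+\zeta^2}.$$
The shock is admissible if $\sigma>c_I$. The state behind it is
$$v=an,\quad a=\frac2{\gamma+1}\Big(\sigma-\frac{c_I^2}\sigma\Big),\quad p=p_I+\rho_I\sigma a,\quad h=h_I+\sigma a-\frac{a^2}2.\tag{8}$$
Here $0<a<\sigma$, and $a,p,s$ increase with $\sigma$, with $s_\sigma=a^2/(\sigma h)$. We call a shock point *normal* if $\zeta=0$.

Define the curvature by $n'=\kappa n^\perp$. It is positive where the region behind the shock is convex. Then
$$\sigma'=\kappa\zeta,\qquad \zeta'=1-\kappa\sigma,\qquad rr'=\zeta.\tag{9}$$
Since $z=-(\sigma-a)n-\zeta n^\perp$, differentiating (8) and using (4) gives
$$p'=p_\sigma\kappa\zeta,\qquad \frac{n\cdot M\nabla p}\rho=z\times v'=-\kappa g,\qquad\text{where } g=a(\sigma-a)-a_\sigma\zeta^2.\tag{10}$$

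### 2.5 Shock polar

Hold $\xi$ fixed and vary the polar angle $\nu$ of $n$. The same computation gives $d\sigma/d\nu=\zeta$ and $q^2\,d\alpha/d\nu=-g$. So $g>0$ on the part of the shock polar where a stronger shock deflects the flow less.

**Definition 1.** A shock is *strong-type* at a point if $g>0$ there, *critical-type* if $g=0$, and *weak-type* if $g<0$.

For an ideal gas this is the usual distinction: of the two shocks with a given deflection, the stronger one is strong-type, and it has $L<1$ behind it [6].

## 3 Considerations for transonic reflected shocks of either type

Let $E$ be the open pseudo-subsonic region, a Jordan domain. It lies above the horizontal line $\xi_2=w>0$, which contains the reflection wall $A$. The reflection point $\xi_r$ is the left end of $A$. The reflected shock $S$ runs from a point $\xi_0$ to $\xi_r$, with $E$ on its left. Boundary arcs do not include their endpoints.

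### 3.1 Classical regular reflection

Let $\theta\in(0,\pi/2)$ be the ramp angle, $e=(\cos\theta,\sin\theta)$, and $u$ the velocity jump of the incident shock. The walls move with velocity $\xi_c=ue$, so $\xi_c$ is the wall corner and $w=u\sin\theta$. The boundary of $E$ consists of $A$, $S$ and the opposite wall $B$, which runs from $\xi_c$ in direction $e$ to $\xi_0$. The slip condition and (8) give $n=e$ at $\xi_0$, so $\xi_0$ is a normal point.

Define $\sigma_N>0$ by $a(\sigma_N)=u$, and let $p_N=p(\sigma_N)$. This is the pressure after head-on reflection. The equation $a(\sigma)=u$ is quadratic, and its other root is the speed of the incident shock. Hence
$$\xi_r\cdot e=\tfrac{\gamma+1}2u-\sigma_N<0.\tag{11}$$

### 3.2 Supersonic wedge flow

Here $\xi_r$ is the wedge tip. Far from it the shock is horizontal, with a constant state $H$ of velocity $(0,w)$ behind it. The boundary of $E$ consists of $A$, $S$ and an arc $P$ of the sonic circle of $H$, which joins the right end of $A$ to $\xi_0$. The flow equals $H$ on $\overline P$, and $n=(0,1)$ at $\xi_0$. For the ramp we put $P=\emptyset$.

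### 3.3 Candidates and results

**Definition 2.** A *transonic RR* is a flow in such a region $E$ with the following properties.

* (a) $\overline S$ is $C^1$. The flow is continuous near $\overline S\cup\overline P$ and satisfies (8) on $\overline S$ with $\sigma>c_I$.
* (b) $p>0$ is continuous on $\overline E$, and $\rho$ lies between positive constants. There is a finite set $Z$ of *stagnation points*, containing $\xi_c$ for the ramp, at which $z\to0$.
* (c) On compact subsets of $\overline E\setminus(Z\cup\overline P\cup\{\xi_r\})$, $L$ stays away from $0$ and $1$ with $L<1$, while $p$ and $z/q$ are Lipschitz. At the walls $z$ is tangential.
* (d) On the set in (c) the flow is $C^1$ and solves (1), except on finitely many streamlines (*slip lines*) that stay away from $\overline S\cup\overline P$.

No derivatives are assumed at the reflection point or at stagnation points. Since $n=v/|v|$ on the shock, $S$ is $C^2$; for the ramp this holds up to $\xi_0$.

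At wall points the next definition refers to the mirror-extended flow. The *index* $j$ of the corner is defined by the condition that $\alpha$ increases by $j\pi-\theta$ along a small arc from $B$ to $A$. A flow that arrives along $B$ and turns onto $A$ has $j=0$.

**Definition 3.** A stagnation point $y\ne\xi_c$ is a *node* if it is asymptotically stable for the streamlines; its index is then $1$. It is a *saddle* if its index is negative and some streamline emanates from it. The following stagnation points are *simple*:

* every saddle;
* a node $y$ that is a saddle point of the pressure, meaning that there is an arc through $y$ on which $p<p(y)$ except at $y$, while $p>p(y)$ at points arbitrarily close to $y$ on both sides of the arc;
* the corner, if $j\le0$ and some streamline emanates from it.

This is a nondegeneracy condition. If the flow is smooth at $y$, then (1) shows that $\nabla v$ is trace-free and that $\nabla^2p=\rho(\nabla v-(\nabla v)^2)$ at $y$. So $\nabla v$ is symmetric, with eigenvalues $\pm\mu$, and $\nabla^2p$ has eigenvalues $\rho\mu(1-\mu)$ and $-\rho\mu(1+\mu)$. For $\mu>1$ we have a saddle, and for $0<\mu<1$ a simple node. Only $\mu=0,1$ are left out. Definition 3 keeps this topology but allows unbounded vorticity and multivalued entropy.

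**Theorem 1.** *Consider a transonic RR, at a ramp or a wedge, whose stagnation points are simple. Then the reflected shock is not strong-type at $\xi_r$. Moreover it is convex, that is, $\kappa\ge0$ on $S$.*

**Theorem 2.** *Consider a transonic RR without slip lines whose only stagnation point, apart from the corner, is one node, simple or not. At a wedge it is not strong-type. At a ramp it is not strong-type if $p(\xi_r)\ge p_N$, or if $\sin^2\theta\ge(\gamma+1)/4$.*

**Theorem 3.** *Fix $\gamma$ and the incident shock. For $\theta$ close to $\pi/2$ the ramp has no solution satisfying (a) with $L\le1$ behind $S$, even if the flow in $E$ is only a bounded weak entropy solution with $\rho,p$ bounded away from $0$.*

### 3.4 Extrema

**Shock angles.** Let $\varphi\in(0,\pi)$ be the polar angle of $\xi$. On $\overline S$ we have $\varphi'=\sigma/r^2>0$, and we take $\nu=\varphi-\arctan(\zeta/\sigma)$.

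At $\xi_r$ the slip condition reads $a\sin\nu=w$. The shock leaves the wall upwards, so $\cos\nu\le0$. Equality would give $\sigma=w=a$, which is impossible. Therefore
$$\nu(\xi_0)\le\pi/2<\nu(\xi_r)<\pi.\tag{12}$$
Since $z\cdot n<0$, the vector $z(\xi_r)$ points to the right, and $\zeta(\xi_r)>0$. For the wedge, $a(\xi_r)>w$ gives $p(\xi_r)>p_H$.

The pressure is not constant in $E$. Otherwise (10) would give $\kappa\zeta=\kappa g=0$, hence $\kappa=0$ on $S$, contrary to (12).

Call $y$ a *peak* if, for some $\lambda<p(y)$, it maximizes $p$ on its component of $\{p>\lambda\}$. Define *pits* in the same way with minima.

**Lemma 1.** *Every peak or pit is a stagnation point, a point of $\overline P$, a normal point of the shock, or $\xi_r$. A peak at a normal point outside $\overline P$ has $\kappa<0$. A peak or pit in $Z\cup\{\xi_r\}$ is a strict local extremum.*

*Proof.* A weak solution of a uniformly elliptic divergence-form equation, with bounded coefficients and no zeroth-order term, is constant if it has an interior extremum [10, Theorem 8.19]. Apply this to (5), after mirror reflection at a wall. A peak or pit in $(E\cup A\cup B)\setminus Z$ would make $p$ constant on the connected set $E\setminus Z$, which we have excluded.

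Near $S$ the coefficients of (5) are $C^1$, so the Hopf lemma [10, Lemma 3.4] applies: at a peak $y\in S$, the gradient $\nabla p$ is a positive multiple of $n$. By (10), $\kappa\zeta=0$ and $\kappa g<0$. Hence $\zeta=0$, so $g>0$ and $\kappa<0$. At a pit we get $\zeta=0$ in the same way. For the ramp, the point $\xi_0$ is treated after reflection across $B$, which leaves the coefficients Lipschitz and the shock $C^2$.

Points of $Z\cup\{\xi_r\}$ are isolated in the resulting list, which gives the last claim. ∎

**Shock.** By a *shock arc* we mean a component of $\{\zeta\ne0\}$ in $S$. It contains no peaks or pits, and $r$ is strictly monotone along it.

**Lemma 2.** *Let $y$ be a normal point with $\kappa(y)<0$. Then the closure of some shock arc ending at $y$ contains a point with $p>p(y)$.*

*Proof.* By (9), $\zeta'(y)>0$. So $y$ is an isolated normal point, and $r$ increases away from $y$ along the adjacent arcs. Suppose that $\sigma\le r_y:=|y|$ on their closures. Their far ends cannot be normal, since there we would have $\sigma=r>r_y$. So the arcs extend to the ends of $S$. Along them
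$$\Big|\frac{d\varphi}{dr}\Big|=\frac\sigma{r\sqrt{r^2-\sigma^2}}\le\frac{d}{dr}\arccos\frac{r_y}r,$$
and therefore
$$|\varphi-\varphi(y)|\le\arccos\frac{r_y}r\le\arccos\frac\sigma r=\Big|\arctan\frac\zeta\sigma\Big|.$$
The signs of $\zeta$ and $\varphi-\varphi(y)$ agree. Thus $\nu(\xi_r)\le\varphi(y)\le\nu(\xi_0)$, contrary to (12). ∎

**Stagnation points.** A simple node is neither a peak nor a pit, by definition.

**Lemma 3.** *A stagnation point $y$ from which a streamline emanates is not a pit.*

*Proof.* Otherwise $y$ is a strict local minimum. Then $b_{p(y)}$ has a positive lower bound on each small circle around $y$, and it tends to $0$ at $y$. The emanating streamline crosses such a circle. By continuous dependence, so do streamlines that start arbitrarily near $y$ and are not slip lines. But $b_{p(y)}$ decreases along these, by (2). ∎

### 3.5 Counting maxima

In this subsection all stagnation points are simple. Glue $\overline E$ to its mirror image along the walls. The result is a closed topological disc $\hat E$, on which $p$ is continuous. Its boundary consists of two copies of $\overline S\cup\overline P$. For the wedge the two copies of $\overline P$ form one arc $\hat P$. By Lemmas 1 and 3, all pits lie on $\partial\hat E$.

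**Index.** Let $N$ and $K$ be the numbers of nodes and saddles in $\hat E$, not counting the corner. The field $z$ points into $\hat E$ along the whole boundary, so the indices add up to $1$. Explicitly, $\alpha$ increases by $\pi-\theta$ along $S$ for the ramp, and by $\pi$ along $P\cup S$ for the wedge. This must equal $2\pi$ times the interior indices, plus $\pi$ times the wall indices, plus $j\pi-\theta$ for the corner. Since $j\le0$,
$$N\ge K+1.\tag{13}$$

**Cells.** Call a point of a shock arc a *dip* if the same arc contains points of higher pressure on both sides of it.

**Lemma 4.** *Choose $m\ge0$ dips in different shock arcs of $\partial\hat E$. There is a finite union $F$ of arcs with the following properties.*

* *$F$ meets $\partial\hat E$ only in pits and in the chosen dips.*
* *$\hat E\setminus F$ has $N+m+1$ components, called cells.*
* *The maximum of $p$ over the closure of a cell is not attained on $F$.*

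*Proof.* Give each node its pressure as *level*. Give each chosen dip a level slightly above its pressure, so that its arc still has points above that level on both sides. We treat these $N+m$ points in order of increasing level, starting with $F=\emptyset$.

Let $y$ be the next point and $\lambda$ its level. On the arcs drawn so far we have $p<\lambda$, except at earlier nodes. These arcs meet $\partial\hat E$ only in pits and earlier dips. So $y$ does not lie on them.

Every component of $\{p<\lambda\}$ contains a pit. Hence each point of this open set can be joined within it to a pit, by an arc through the interior of $\hat E$. If $y$ is a dip, draw one such arc from $y$. If $y$ is a node, draw two, one after the other, which start along the two descending branches of Definition 3. Stop each arc when it first meets something drawn earlier.

The plane graph $\partial\hat E\cup F$ stays connected and gains one independent cycle, which passes through $y$. So exactly one cell is divided in two, and the parts lie on opposite sides of the new curve at $y$. Both parts contain points with $p>\lambda$, whereas $p\le\lambda$ on $F$. The other cells are unchanged. ∎

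Call a maximum point of $p$ in a cell a *top*. Tops are peaks, and different cells have different tops. By Lemma 1 a top is a saddle, the point $\xi_r$, the corner, a point of $\hat P$, or a normal point with $\kappa<0$. Tops of the last kind will be called *shock tops*.

At most one cell has a top on $\hat P$. Indeed, $p<p_H$ on the part of $F$ bounding such a cell, so the connected set $\hat P$ lies entirely in it. Therefore
$$\text{at most }K+2\le N+1\text{ cells have a top that is not a shock top.}\tag{14}$$

**Proposition 1.** *If all stagnation points are simple, then $p$ has a strict local maximum at $\xi_r$, and $\kappa\ge0$ on $S$.*

*Proof.* First take $m=0$. Then no shock arc meets $F$, so Lemma 2 excludes shock tops. There are $N+1$ cells, so every possibility counted in (14) must occur. In particular $\xi_r$ is a top, hence a strict local maximum. For the wedge, the points of $\hat P$ are tops as well. Since no point of $S$ is a top, $p<p_H$ on $S$ near $\xi_0$.

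Now we prove convexity. Call the end of a shock arc at which $r$ is larger its *outer* end, and the other its *inner* end. The pressure at the outer end is strictly larger than at nearby points of the arc. If that end is normal, this follows from $\sigma\le r$. Otherwise the end is $\xi_r$ or $\xi_0$, and we have just shown it. By (9), $d\sigma=\kappa r\,dr$. So a shock arc on which $\kappa<0$ somewhere contains a dip.

Suppose $\kappa<0$ somewhere on $S$. As $\zeta'>0$ there, this also happens on a shock arc $J$. Let $y$ be the inner end of $J$. Choose a dip in $J$, and its mirror image. If $y\in S$ and $y$ is normal with $\kappa(y)<0$, also choose a dip in the other arc ending at $y$, and its mirror image. Apply Lemma 4.

By Lemma 2, a shock top is the inner end of an arc containing a chosen dip. So it is $y$ or the mirror image of $y$. There are three cases:

* $y$ is not a normal point with $\kappa<0$. Then $m=2$ and there are no shock tops.
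* $y=\xi_0$, which is its own mirror image for the ramp. Then $m=2$ and there is at most one shock top.
* $y\in S$ is normal with $\kappa<0$. Then $m=4$ and there are at most two shock tops.

In each case there are fewer than $m$ shock tops. As there are $N+m+1$ cells, this contradicts (14). ∎

**Remark (cores).** The flow near a node may roll up, or be turbulent, without affecting this proof. Let $Q$ be a closed disc in the interior of $\hat E$, away from the corner, and centred on the wall if it meets one. Drop all assumptions inside $Q$ and its mirror image. Suppose that the flow is $C^1$ near $\partial Q$ from outside, that $z$ points into $Q$, and that for some $\lambda$:

* $p-\lambda$ changes sign at least four times along $\partial Q$;
* $(p-\lambda)\,\partial_np>0$ at each critical point of $p|_{\partial Q}$, where $n$ is the outer normal of $Q$.

Extend $p-\lambda$ into $Q$ homogeneously of degree one about the centre. The extension has a saddle point at the centre and no local extremum in $Q$, and $z$ has index $1$ along $\partial Q$. So $Q$ counts as a simple node. Proposition 1, and with it Theorem 1, therefore allows finitely many disjoint cores of this kind.

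### 3.6 One arbitrary node

In this subsection there are no slip lines. The first lemma extends the maximum principle to singular nodes.

**Lemma 5.** *The global maximum of $p$ is not attained at a node.*

*Proof.* Suppose it is attained at the node $y$, and put $p_*=p(y)$ and $b=b_{p_*}$. The maximum is locally strict by Lemma 1. Let $\omega=2\pi$ if $y\in E$, and $\omega=\pi$ if $y$ is on a wall.

By (3), $b\ge\frac12|\xi-y|^2$ near $y$. For small $\beta_0$, the points near $y$ with $b\le\beta_0$ form a compact neighbourhood $V$. By (2), $db/d\tau\le-2b$. So $V\setminus\{y\}$ is swept out by the streamlines entering through $\Gamma=\{b=\beta_0\}$. Let $\tau=0$ on $\Gamma$, and let $dm$ be the flux of $(p/p_*)^{1/\gamma}z$ through $\Gamma$. By (2),
$$(p/p_*)^{1/\gamma}\,d\xi=e^{-2\tau}\,d\tau\,dm.$$
Along each streamline $e^{2\tau}b$ decreases to a limit $b_\infty\in[0,\beta_0]$.

Let $\tau_\beta$ be the time at which $b=\beta$. The set $\{b<\beta\}\subset V$ has area at most $\omega\beta$. The divergence theorem and (2) then give $\int e^{-2\tau_\beta}\,dm\le2\omega\beta$. Divide by $\beta$ and let $\beta\downarrow0$. By monotone convergence,
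$$\int_\Gamma\frac{dm}{2b_\infty}\le\omega.\tag{15}$$

For $\lambda<p_*$ close to $p_*$, let $D\subset V$ be the component of $\{p>\lambda\}$ containing $y$. Put $\epsilon=h(p_*,s)-h(\lambda,s)$. This is constant on streamlines, and $b_\lambda=b+\epsilon$. Moreover $\epsilon\ge\epsilon_0:=c_0(1-\lambda/p_*)$, where $c_0>0$ does not depend on $\beta_0$ or $\lambda$.

A node has index $1$, so $\alpha$ increases by $\omega$ along the isobars bounding $D$. Now use (7), (6), the bound $b\ge b_\infty e^{-2\tau}$, and (15):
$$\omega\le-\int_D\nabla\cdot Y_\lambda\le\Big(\frac{p_*}\lambda\Big)^{1/\gamma}\int_\Gamma\int_0^\infty\frac{\epsilon\,e^{-2\tau}\,d\tau\,dm}{(b_\infty e^{-2\tau}+\epsilon)^2}$$
$$=\Big(\frac{p_*}\lambda\Big)^{1/\gamma}\int_\Gamma\frac{dm}{2(b_\infty+\epsilon)}\le\Big(\frac{p_*}\lambda\Big)^{1/\gamma}\frac{\beta_0}{\beta_0+\epsilon_0}\,\omega.$$
Letting $\lambda\uparrow p_*$ yields $c_0/\beta_0\le1/\gamma$. This is false for small $\beta_0$. ∎

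**Lemma 6.** *Suppose that $A$ or $B$ is free of stagnation points, and that the global maximum $p_c$ of $p$ is attained at the corner. Then $p_c\le p_N$.*

*Proof.* If $A$ is free, it is a streamline from $\xi_r$ to $\xi_c$, and (3) gives $|\xi_c-\xi_r|\le q(\xi_r)=|v(\xi_r)-\xi_r|$. But by (12), $v(\xi_r)$ lies strictly between $\xi_r$ and $\xi_c$. So $A$ is not free, and $B$ is a streamline from $\xi_0$ to $\xi_c$.

Let $\sigma_0,a_0,s_0$ be the values at $\xi_0$. By (8), $\frac12q^2+h=h_I+\frac12\sigma_0^2$ there. Since $|\xi_0-\xi_c|=\sigma_0-u$, (3) becomes
$$h(p_c,s_0)\le k(\sigma_0),\qquad k(\sigma):=h_I+\sigma u-\tfrac12u^2.$$
The left side is at least $h(\xi_0)=h_I+\sigma_0a_0-\frac12a_0^2$. As $a_0,u<\sigma_0$, this gives $a_0\le u$, that is, $\sigma_0\le\sigma_N$.

For $\sigma\in[\sigma_0,\sigma_N]$ define $\Pi(\sigma)$ by $h(\Pi,s(\sigma))=k(\sigma)$. With $a$ and $h$ as in (8), the inequality $a\le u$ implies $k/u\le h/a$. Hence
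$$\frac{\gamma-1}\gamma\,\frac{\Pi_\sigma}\Pi=\frac uk-\frac{a^2}{\sigma h}\ge\frac ah\Big(1-\frac a\sigma\Big)>0.$$
Therefore $p_c\le\Pi(\sigma_0)\le\Pi(\sigma_N)=p_N$. ∎

**Proposition 2.** *Let the only stagnation point apart from the corner be one node. For the ramp assume $p(\xi_r)\ge p_N$. Then $p$ attains its global maximum at $\xi_r$, and the maximum is locally strict.*

*Proof.* A global maximum point is a peak. It is not a normal point by Lemma 2, not the node by Lemma 5, and not on $\overline P$ because $p_H<p(\xi_r)$. If it is the corner, Lemma 6 shows that the maximum is at most $p_N\le p(\xi_r)$. Now apply Lemma 1. ∎

## 4 Non-existence for strong-type shocks

We now show that a strong-type shock is incompatible with the maximum found in Section 3. The flow is only continuous at $\xi_r$, so we use an integral argument.

**Proposition 3.** *If $p$ has a strict local maximum at $\xi_r$, then the shock is not strong-type there.*

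*Proof.* Let $\lambda=p(\xi_r)-\epsilon$ with $\epsilon>0$ small, and let $D$ be the component of $\{p>\lambda\}$ containing $\xi_r$. Its diameter $\delta$ tends to $0$ with $\epsilon$. Its boundary consists of finitely many isobars, wall segments and shock segments. On $\overline D$ the angle $\alpha$ has a continuous branch, and $Y_\lambda=z/q^2+O(\epsilon)$. By (6),
$$\oint_{\partial D}(\alpha'+Y_\lambda\cdot n)=\int_D\nabla\cdot Y_\lambda=O(\epsilon\delta^2).\tag{16}$$
To justify this at $\xi_r$, remove a small disc and let its radius tend to $0$. Its contribution vanishes because $\alpha$ is continuous and $Y_\lambda$ is bounded.

**Wall and isobars.** The integrand in (16) is zero on the wall. It is nonpositive on the isobars, by (7).

**Shock.** By (4) and (10), the integrand is
$$-f\,p'+O(\epsilon),\qquad f=\frac g{q^2p_\sigma\zeta}.$$
Since $\zeta(\xi_r)>0$, near $\xi_r$ the coefficient $f$ is a smooth function of $(p,r)$. Put $G(p,r)=\int_\lambda^pf(\tilde p,r)\,d\tilde p$. Then $G_r=O(\epsilon)$ and $|r'|\le1$, so $fp'=G'+O(\epsilon)$.

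The function $G$ vanishes at all ends of the shock segments except $\xi_r$, where the last segment ends. The segments have total length $O(\delta)$. So the shock contributes
$$-G(\xi_r)+O(\epsilon\delta)=-f(\xi_r)\,\epsilon+o(\epsilon).$$

Inserting this in (16) gives $f(\xi_r)\,\epsilon\le o(\epsilon)$. Hence $g(\xi_r)\le0$. ∎

**Proof of Theorem 1.** Combine Propositions 1 and 3. ∎

**Proof of Theorem 2.** By Propositions 2 and 3, it remains to show that a strong-type shock has $p(\xi_r)\ge p_N$ when $\sin^2\theta\ge(\gamma+1)/4$.

Consider shocks through $\xi_r$ with normal angle $\nu$. The slip condition is $a\sin\nu=w$. For $\nu=\pi-\theta$, (11) gives
$$\sigma=2w\sin\theta-\xi_r\cdot e=\sigma_N+\big(2\sin^2\theta-\tfrac{\gamma+1}2\big)u\ge\sigma_N.$$
So $a\ge u$, and $a\sin\nu\ge w$ for this angle. For admissible $\nu\ge\varphi(\xi_r)$ we have instead $a\sin\nu<|\xi_r|\sin\varphi(\xi_r)=w$. Hence some reflected shock has $\nu\ge\pi-\theta$, and therefore $a=w/\sin\nu\ge u$. The strong-type shock is the strongest reflected shock, so its pressure is at least $p_N$. ∎

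**Proof of Theorem 3.** By (8),
$$c^2-(\sigma-a)^2=\tfrac{\gamma+1}2a(\sigma-a)<\sigma^2.$$
So $L\le1$ implies $|\zeta|<\sigma$ on $S$. This gives $|d\log r|\le d\varphi$ and $\sigma\ge r/\sqrt2$, hence $\sigma\ge\exp(-\pi)|\xi_r|/\sqrt2$ on all of $S$. By (11), $|\xi_r|\to\infty$ as $\theta\uparrow\pi/2$. Thus the entropy behind $S$ tends to $\infty$ uniformly.

On the other hand, consider the relative energy
$$\mathcal F=\rho\big(\tfrac12|v-\xi_c|^2+h/\gamma-h_I-h_I(s-s_I)\big)+p_I.$$
It is nonnegative, because the internal energy $h/\gamma$ is a convex function of $(1/\rho,s)$. Conservation of mass and energy, together with the entropy inequality, gives
$$\nabla\cdot\big(\mathcal Fz+(p-p_I)(v-\xi_c)\big)+2\mathcal F\le0,$$
with no flux through the walls. Integrate over $E$ and use the shock relations:
$$0\le2\int_E\mathcal F\le\rho_I\int_S\sigma\big(\tfrac12u^2-h_I(s-s_I)\big).$$
The right side is negative for $\theta$ close to $\pi/2$, a contradiction. ∎

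## 5 Conclusion

The selection of the weak-type shock by the global flow does not depend on irrotationality. For the full Euler equations, in the classes considered, the pressure must have a local maximum at the reflection point, and a strong-type shock cannot support one. If the stagnation points are simple, the reflected shock is also convex.

As in [8], these statements concern a class of candidates and do not assert existence. We have not shown that every Euler solution belongs to the class. Outside the range of Theorem 3, a strong-type reflection satisfying Definition 2 is not excluded entirely. It would need a non-simple stagnation point, such as a vortex, that cannot be enclosed in a core. At a wedge it would also need a slip line or a second stagnation point. Whether such separated flows exist remains open.
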